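\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[$C^0$-rigidity of the positive energy theorem]{Rigidity of the spacetime positive energy theorem with $C^0$ decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete metric with nonnegative scalar curvature that approaches the Euclidean metric $\delta$ faster than the Schwarzschild metric does is flat. This was conjectured by Gromov and proved by Chu--Lee--Wan, Mazurowski--Yao and You--Zhang. We extend it to initial data sets $(M^n,g,k)$ satisfying the dominant energy condition, for all $n\geq3$. If $g-\delta=o(|x|^{2-n})$ and $\tr_gk=o(|x|^{-n/2})$ on one end, then the data form a spacelike slice of Minkowski space. Both rates are sharp. Nothing is assumed about derivatives, the trace-free part of $k$, the other ends, or spin. We deduce this from a positive energy theorem with rigidity, in which $g-\delta=O(|x|^{-\sigma})$, $\sigma>(n-2)/2$, is required only in $C^0$.
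\end{abstract}

\maketitle

\section{Introduction}

Lower bounds on scalar curvature survive uniform convergence of metrics \cite{Gromov2014,Bamler}. This led Gromov \cite[Section 3.11]{GromovFour} to conjecture that the rigidity in the positive mass theorem needs no control of derivatives at infinity. The conjecture was settled by Mazurowski--Yao \cite{MY1,MY2} and You--Zhang \cite{YZ} on $\R^3$, and by Chu--Lee--Wan in higher dimensions.

\begin{thm}[\cite{CLW}]\label{thm:CLW}
Let $(M^n,g)$, $n\geq4$, be a smooth manifold with $\scal(g)\geq0$. Suppose that the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^n$, and that $|g-\delta|=o(|x|^{2-n})$ in this chart. Then $(M,g)$ is isometric to $\R^n$.
\end{thm}

Nonnegative scalar curvature is the time-symmetric case of the dominant energy condition. Our purpose is to remove time symmetry from Theorem~\ref{thm:CLW}.

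\begin{defn}
An initial data set $(M^n,g,k)$ is a smooth, connected, complete Riemannian manifold without boundary, together with a smooth symmetric $2$-tensor $k$. It satisfies the dominant energy condition if $\mu\geq|J|_g$, where
\[
2\mu=\scal(g)+(\tr_gk)^2-|k|_g^2,\qquad J=\dv_g\big(k-(\tr_gk)g\big).
\]
A coordinate end is a component of the complement of a compact set, together with a diffeomorphism onto the exterior of a closed ball in $\R^n$.
\end{defn}

The spacetime positive energy theorem says that asymptotically flat data with the dominant energy condition have nonnegative ADM energy. It is due to Schoen--Yau \cite{SY} for $n=3$, Witten \cite{Witten} for spin manifolds and Eichmair \cite{Eichmair2013} for $n\leq7$. Following the work of Brendle--Wang \cite{BW1}, it is now known in all dimensions \cite{BW2,HKLZ}. See \cite{SY,BC,Eichmair2013,HL} for the equality case and \cite{Tsang} for arbitrary ends. The usual hypotheses are $g-\delta=O_2(|x|^{-\sigma})$ and $k=O_1(|x|^{-1-\sigma})$ with $\sigma>(n-2)/2$, together with the integrability of $\mu$ and $J$. Our main result uses only the size of $g-\delta$ and of the mean curvature $\tr_gk$.

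\begin{thm}\label{thm:main}
Let $(M^n,g,k)$, $n\geq3$, be an initial data set satisfying the dominant energy condition. Suppose that on some coordinate end
\begin{equation}\label{eqn:fast}
|g-\delta|=o(|x|^{2-n}),\qquad \tr_gk=o(|x|^{-n/2}).
\end{equation}
Then $(M,g)$ is isometric to an entire spacelike graph in Minkowski space $\R^{1,n}$ whose second fundamental form is $k$.
\end{thm}

When $k=0$ the graph is a hyperplane, so Theorem~\ref{thm:main} contains Theorem~\ref{thm:CLW}.

\begin{rem}
Neither $o$ in \eqref{eqn:fast} can be replaced by $O$, however small the constant. The first rate is that of the static slice of the Schwarzschild spacetime. The second is that of its Painlev\'e--Gullstrand slice, which is intrinsically flat. Complete examples are given in Appendix~\ref{sec:append}. Note that \eqref{eqn:fast} does not imply $\tr_gk\in L^2$.
\end{rem}

Theorem~\ref{thm:main} comes from the equality case of an inequality that holds in the whole classical range of decay rates. Fix a smooth radial function $0\leq\chi\leq1$ with $\chi=1$ for $|x|\leq1$ and $\chi=0$ for $|x|\geq2$, such that all positive powers of $\chi$ and of $1-\chi$ are smooth. The standard cutoff built from $e^{-1/t}$ will do. Write $\chi_r=\chi(\cdot/r)$, $h=g-\delta$ and
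\begin{equation}\label{eqn:energy}
E(r)=\frac1{c_n}\int\pi_{ij}\,\partial_i\partial_j\chi_r\,dx,\qquad \pi=h-(\tr_\delta h)\delta,\quad c_n=2(n-1)|\mathbb S^{n-1}|.
\end{equation}
After an integration by parts, $E(r)$ is an average of the ADM flux integrals over the spheres of radii between $r$ and $2r$. It is a form of the $C^0$ local mass of Burkhardt-Guim \cite{BG1}, and it converges to the ADM energy whenever the latter exists.

\begin{thm}\label{thm:energy}
Let $(M^n,g,k)$, $n\geq3$, be an initial data set satisfying the dominant energy condition. Suppose that on some coordinate end
\[
|g-\delta|=O(|x|^{-\sigma})\ \text{ for some }\sigma>\tfrac{n-2}2,\qquad \tr_gk=o(|x|^{-n/2}).
\]
Then $\liminf_{r\to\infty}E(r)\geq0$. If equality holds, then the conclusion of Theorem~\ref{thm:main} holds.
\end{thm}

Under \eqref{eqn:fast} we have $E(r)\to0$, so Theorem~\ref{thm:main} follows. For $k=0$ there are closely related results that also allow continuous metrics. Mazurowski--Yao \cite{MY2} proved positivity and rigidity on $\R^3$, and Burkhardt-Guim \cite{BG2} proved positivity for metrics on $\R^n$ that are everywhere close to $\delta$. We know of no earlier result under $C^0$ decay with $k\neq0$. Our data are smooth, and we do not treat the linear momentum.

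The proof in \cite{CLW} runs the Ricci--DeTurck flow on all of $M$, and there is no reason for this to preserve the dominant energy condition. The classical way to eliminate $k$ is Jang's equation \cite{SY}. Under our hypotheses, however, the usual gradient estimates for its solution $f$ are not uniform at infinity, so the Jang metric $g+df^2$ is not known to be even $C^0$ asymptotically flat. We therefore apply the two tools on disjoint regions.

In Section~\ref{sec:RDF} we flatten $g$ across a single annulus, by stopping the Ricci--DeTurck flow at a time that depends on the point. In Section~\ref{sec:k} the same construction, applied at all scales, gives integral bounds on the whole tensor $k$. In Section~\ref{sec:Jang} we solve Jang's equation with a capillary term of variable strength. This term pays for cutting off $k$, and it makes the graph horizontal before the annulus is reached. The bounds on $k$ give a uniform Sobolev inequality on the graph, which replaces the gradient estimate. In Section~\ref{sec:rigidity} we let the annulus go to infinity. There, as in Brendle--Wang \cite{BW2}, we combine the capillary equation with the shielding method of Lesourd--Unger--Yau \cite{LUY}.

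\section{The positive energy theorem and quadratic forms}

We write $A(a,b)=\{a\leq|x|\leq b\}$, $B_r$ for Euclidean balls, and $\partial$ for Euclidean derivatives. For a vector field $X$ we put
\[
\Q_g(X)=2|X|_g^2-2\dv_gX .
\]
We use the positive energy theorem only in the following special case.

\begin{thm}[\cite{SY,Eichmair2013,BW2,HKLZ}]\label{thm:PET}
Let $(N^n,g,k)$, $n\geq3$, be an orientable initial data set satisfying the dominant energy condition. Suppose that the complement of a compact set is a coordinate end on which $k=0$ and $g=\psi^{2/(n-2)}\delta$, where $\psi=1+a|x|^{2-n}+O(|x|^{1-n})$ is a Euclidean harmonic function. Then $a\geq0$.
\end{thm}

The next lemma converts it into a statement about quadratic forms. The use of a pure trace tensor for shielding follows Lee--Lesourd--Unger \cite{LLU}. Let $\kappa=2/(n-2)$.

\begin{lma}\label{lma:form}
Let $(N^n,g)$ be connected and orientable, and isometric outside a compact set to the exterior of a Euclidean ball. Let $\Phi$ and $X$ be smooth and let $V_1\geq0$ and $V_2$ be bounded, all with compact support. Suppose that
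\[
\scal(g)+\Phi^2-2|\nabla\Phi|\geq\Q_g(X)+V_1+V_2 .
\]
Suppose also that $\|\phi\|^2_{L^{2n/(n-2)}(\operatorname{supp}V_2)}\leq C_S\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty(N)$, and that $C_S\|V_2\|_{L^{n/2}}\leq\kappa/4$. Then
\[
\inf_{\phi\in C_c^\infty(N)}\int_N\Big(\frac\kappa2|\nabla\phi|^2+V_1(1+\phi)^2\Big)\leq-\int_NV_2+\frac{4C_S}\kappa\|V_2\|_{L^{2n/(n+2)}}^2 .
\]
\end{lma}

\begin{proof}
Fix a large compact set $K$. For small $\iota>0$, choose a smooth function $Q$ with $0\leq\scal(g)+\Phi^2-2|\nabla\Phi|-Q\leq\iota1_K$. Since $\int(2|\nabla\psi|^2+\Q_g(X)\psi^2)=2\int|\nabla\psi+\psi X|^2$, we have
\[
I(\psi):=\int\big((2+\kappa)|\nabla\psi|^2+Q\psi^2\big)\geq\int\big(\kappa|\nabla\psi|^2+(V_1+V_2-\iota1_K)\psi^2\big).
\]
For small $\iota$ the form $I$ is coercive on $C_c^\infty(N)$. Hence $(2+\kappa)\Delta\psi=Q\psi$ has a positive solution $\psi=1+a|x|^{2-n}+O(|x|^{1-n})$, and $\inf_\phi I(1+\phi)$ is a positive multiple of $-a$.

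Put $\tilde g=\psi^{2/(n-2)}g$ and $\tilde k=\frac1{n-1}\psi^{-1/(n-2)}\Phi\,\tilde g$. The formula for a conformal change gives
\[
2\psi^{\frac2{n-2}}(\tilde\mu-|\tilde J|)\geq\frac{\Phi^2}{n-1}-\frac2{n-2}|\Phi||\nabla\log\psi|+\frac{n-1}{n-2}|\nabla\log\psi|^2\geq0 .
\]
So $a\geq0$ by Theorem~\ref{thm:PET}. Letting $\iota\to0$, we obtain
\[
\inf_\phi\int\big(\kappa|\nabla\phi|^2+(V_1+V_2)(1+\phi)^2\big)\leq0.
\]
The lemma follows by applying the H\"older and Young inequalities to $\int V_2(2\phi+\phi^2)$.
\end{proof}

\section{Ricci--DeTurck flow and local smoothing}\label{sec:RDF}

The following proposition joins a metric to the Euclidean one across an annulus. Its constants do not depend on derivatives of the metric.

\begin{prop}\label{prop:smoothing}
For $0<\alpha<1$ there are $\e_0,C>0$, depending on $n$ and $\alpha$, with the following property. Let $g$ be a smooth metric on $A(\frac18,8)$ with
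\[
|g-\delta|\leq\e\leq\e_0,\qquad\scal(g)\geq-\eta,\qquad\e^{2-\alpha}\leq\eta\leq\e .
\]
Then there are a smooth metric $g'$, a smooth vector field $X$ vanishing near the boundary, and a function $V$ on $A(\frac18,8)$ such that
\begin{enumerate}
\item[(i)] $g'=g$ near $|x|=\frac18$, $g'=\delta$ near $|x|=8$, and $|g'-\delta|\leq C\e$;
\item[(ii)] $\scal(g')\geq\Q_{g'}(X)+V$;
\item[(iii)] $|V|\leq C\e$ and $\int V\,d\mathrm{vol}_{g'}\geq-c_nE(1)-C\eta$.
\end{enumerate}
The same holds with the two boundary spheres exchanged and $E(1)$ replaced by $-E(1)$.
\end{prop}

\begin{proof}
Cut off $g-\delta$ outside $A(\frac16,6)$ and let $g(t)=\delta+h(t)$ be the resulting Ricci--DeTurck flow on $\R^n$,
\[
\partial_tg=-2\Ric+\mathcal L_Yg=g^{ij}\partial_i\partial_jh+O(|\partial h|^2),\qquad Y^l=g^{ij}\Gamma_{ij}^l .
\]
By \cite{Simon,KL} it exists, is smooth up to $t=0$, and satisfies
\begin{equation}\label{eqn:KL}
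|\partial^jh|\leq C_j\e t^{-j/2},\qquad\int_0^1\!\!\int_{B_8}|\partial h|^2\leq C\e^2 .
\end{equation}
In this gauge the scalar curvature satisfies
\begin{equation}\label{eqn:evo}
(\partial_t-g^{ij}\partial_i\partial_j)\scal=2|\Ric|^2 .
\end{equation}
Let $t_0=\e^\alpha$ and fix an integer $N\geq1/\alpha$. Then $\e^2/t_0\leq\eta$ and $\e t_0^N\leq\eta$.

\begin{claim}\label{claim:harnack}
For a suitable $C_0$, the function $S=\scal(g(t))+C_0\eta$ satisfies
\[
t^{3/4}|\partial S|+t^{3/2}|\Ric|^2\leq CS\quad\text{on }A(\tfrac14,4)\times(0,t_0].
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:harnack}]
We first localize the lower bound, in the spirit of \cite{LT}. Let $x_0\in A(\frac15,5)$ and $u=30^{-2}-|x-x_0|^2$. For $C_1$ large, $\e t^Nu^{-2N-2}$ is a supersolution of $\partial_t-g^{ij}\partial_i\partial_j$ on $\{u>\sqrt{C_1t}\}$. On the lateral boundary it is a fixed multiple of $\e/t$. Since $|\scal|\leq C\e/t$, the maximum principle gives $\scal(x_0,t)\geq-\eta-C\e t^N$. So we can choose $C_0$ with $S\geq\eta$ on $A(\frac15,5)\times[0,t_0]$.

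Fix $(x,t)\in A(\frac14,4)\times(0,t_0]$ and put $\rho=t^{3/4}$. By \eqref{eqn:KL}, the coefficients of \eqref{eqn:evo} have bounded derivatives at the scale $\rho$. By the weak Harnack inequality \cite{Trudinger}, the mean of $S$ over $B_\rho(x)\times[t-2\rho^2,t-\rho^2]$ is at most $CS(x,t)$.

Let $p$ be the Taylor polynomial of $S$ at $(x,t)$ of parabolic degree $4N+3$. On this box
\[
|S-p|\leq C\e t^{-1}(\rho/\sqrt t)^{4N+4}\leq C\eta\leq CS(x,t).
\]
So the mean of $|p|$ over the box is at most $CS(x,t)$. All norms on polynomials of a fixed degree are equivalent. Therefore, at $(x,t)$,
\[
\rho|\partial S|+\rho^2(|\partial^2S|+|\partial_tS|)\leq CS .
\]
Together with \eqref{eqn:evo}, this proves the claim.
\end{proof}

Let $0\leq\zeta\leq1$ be a cutoff supported in $A(\frac14,4)$ and equal to $1$ on $A(\frac12,3)$. Put $\theta=t_0\zeta^4$, so that $|d\theta|\leq Ct_0^{1/4}\theta^{3/4}$. Define
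\[
g^\theta=g_{ij}\,(dx^i+Y^id\theta)(dx^j+Y^jd\theta),
\]
where $g_{ij}$ and $Y$ are evaluated at $(x,\theta(x))$. We have $|Y||d\theta|\leq C\e$. So $g^\theta$ is a smooth metric with $|g^\theta-\delta|\leq C\e$. Outside $A(\frac14,4)$ we take $g^\theta$ to be the given metric.

\begin{claim}\label{claim:graph}
There is a smooth vector field $X$, supported in the support of $d\theta$, with $\scal(g^\theta)\geq\Q_{g^\theta}(X)-C_0\eta$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:graph}]
Let $\varphi_t$ be the flow of $-Y$, so that $G(t)=\varphi_t^*g(t)$ is a Ricci flow. The map $x\mapsto y=\varphi_{\theta(x)}^{-1}(x)$ is a local diffeomorphism, and in the coordinates $y$ we have $g^\theta(y)=G(y,\theta(y))$. Its Christoffel symbols are $\Gamma(y,\theta(y))+T$, where $\Gamma$ belongs to $G(t)$ and
\[
T_{ij}^l=\tfrac12G^{lm}(\theta_i\dot G_{jm}+\theta_j\dot G_{im}-\theta_m\dot G_{ij}).
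\]
Consequently
\[
\scal(g^\theta)=\scal(G)+G^{ij}(\theta_l\dot\Gamma^l_{ij}-\theta_i\dot\Gamma^l_{lj})+\dv_{g^\theta}\!\big((G^{ij}T_{ij}^l-G^{lj}T_{ij}^i)\partial_l\big)+T*T .
\]
Insert $\dot G=-2\Ric$ and use the Bianchi identity. The second term becomes $\langle\nabla\scal(G),\nabla\theta\rangle$. The third becomes $-2\dv_{g^\theta}X$, with $X=(\Ric-\scal(G)G)(\nabla\theta)$. Hence, at $t=\theta$,
\[
\scal(g^\theta)-\Q_{g^\theta}(X)+C_0\eta\geq S-C|d\theta||\partial S|-C|d\theta|^2|\Ric|^2\geq(1-Ct_0^{1/4})S\geq0
\]
by Claim~\ref{claim:harnack}.
\end{proof}

It remains to cut off $g(t_0)$. As in \cite{BG1}, we let the cutoff follow the backward heat equation. Put $\xi_t=\sum_{j=0}^N(-t\Delta)^j\chi/j!$. Then $\xi_t=\chi$ outside $A(1,2)$, and $(\partial_t+\Delta)\xi_t=O(t^N)$ together with its derivatives. Since $\chi$ is the $(2N+2)$-th power of a smooth function, $|\Delta^j\chi|\leq C\chi^{1-j/(N+1)}$. Young's inequality then gives $\xi_t\geq-Ct^{N+1}$.

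The flow has the form $\partial_th=\Delta h+\partial\big(O(|h||\partial h|)\big)+O(|\partial h|^2)$. Let $\pi(t)$ be formed from $h(t)$ as in \eqref{eqn:energy}. Differentiating in $t$ and using \eqref{eqn:KL}, we get
\begin{equation}\label{eqn:distortion}
\int\pi_{ij}(t_0)\,\partial_i\partial_j\xi_{t_0}\,dx=c_nE(1)+O(\eta).
\end{equation}

Set $\xi=\xi_{t_0}$ and $g'=\delta+\xi(g^\theta-\delta)$. For $|x|\leq1$ we use Claim~\ref{claim:graph}, and for $|x|\geq2$ the metric is flat. On $A(1,2)$ we have $g^\theta=g(t_0)$, and we use the divergence structure of the scalar curvature, as in \cite{CLW}:
\[
\scal(\delta+h)=\partial_i\partial_j\pi_{ij}+O(|h||\partial^2h|+|\partial h|^2).
\]
At time $t_0$ the error is $O(\eta)$. Hence
\[
\scal(g')=\xi\scal(g(t_0))+2\partial_i(\pi_{ij}\partial_j\xi)-\pi_{ij}\partial_i\partial_j\xi+O(\eta).
\]
The first term is at least $-C\eta$. The second equals $\Q_{g'}(X)+O(\eta)$ with $X^i=-\pi_{ij}\partial_j\xi$. So (ii) holds with $V=-\pi_{ij}\partial_i\partial_j\xi-C\eta$, and (iii) follows from \eqref{eqn:distortion}. For the last assertion, replace $\chi$ by $1-\chi$.
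\end{proof}

\section{Estimates on the second fundamental form}\label{sec:k}

From now on $(M,g,k)$ is as in Theorem~\ref{thm:energy}, with $\sigma<n-2$, and we suppose that
\[
E_*:=\liminf_{r\to\infty}E(r)\in[-\infty,0].
\]
We must show that $E_*=0$ and that the data lie in Minkowski space. We may assume that $M$ is orientable. Indeed, otherwise its orientation cover has at least two ends and satisfies the same hypotheses, which the orientable case excludes.

The letter $R$ denotes a member of a sequence tending to infinity such that, for a large fixed $r_0$,
\begin{equation}\label{eqn:radii}
E(40R)\to E_*,\qquad E(40R)\leq E(r)+C\quad\text{for }r_0/8\leq r\leq40R .
\end{equation}
If $E_*$ is finite, the second condition is automatic. Otherwise we take running minima of $E$. Constants $C,c>0$ may depend on the data but not on $R$.

The dominant energy condition gives
\begin{equation}\label{eqn:scal-k}
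\scal(g)\geq|k|^2-(\tr_gk)^2 .
\end{equation}
Fix $\alpha$ with $\sigma(2-\alpha)>n-2$. After scaling, Proposition~\ref{prop:smoothing} applies on $A(r/8,8r)$ for large $r$, with $\e=Cr^{-\sigma}$ and $\eta=o(r^{2-n})$. In the original units its two versions give
\begin{equation}\label{eqn:V}
|V|\leq Cr^{-2-\sigma},\qquad\int V\geq\mp c_nE(r)-o(1).
\end{equation}

Our first estimate controls $k$ at all small scales.

\begin{lma}\label{lma:morrey}
If $r_0$ is large, then for all $s\geq r_0$ and all $BV$ functions $\phi$ with bounded support,
\[
\int_{|x|>s}|k||\phi|\,dx\leq\int_{|x|>s}|x|^{-1/4}|\partial\phi| .
\]
In particular $\int_{A(r_0,s)}|k|\leq Cs^{n-5/4}$.
\end{lma}

\begin{proof}
Fix a large $r$ and let $\nu=|k|1_{A(r,2r)}dx$. Let $m$ be the supremum of $\rho^{1-n}\nu(B_\rho(y))$ over all balls. It is finite because $k$ is smooth. By the theorem of Meyers--Ziemer \cite{MZ},
\begin{equation}\label{eqn:MZ}
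\int|\phi|\,d\nu\leq Cm\int|\partial\phi|\qquad\text{for }\phi\in C_c^\infty(\R^n).
\end{equation}

Take a ball of radius at most $r/200$ that meets $A(r,2r)$, and rescale it to $B=B_{1/8}$. This does not change $m$. Apply Proposition~\ref{prop:smoothing} with $\eta=\e=Cr^{-\sigma}$, and extend the result by $\delta$ to $\R^n$. By \eqref{eqn:scal-k}, Lemma~\ref{lma:form} applies with $\Phi=0$, $V_1=|k|^21_B$ and $|V_2|\leq C\e1_{B_8}$. It gives $\phi\in C_c^\infty(\R^n)$ with
\[
\int|\partial\phi|^2+\int_B|k|^2(1+\phi)^2\leq C\e .
\]
Applying \eqref{eqn:MZ} to a cutoff of $\phi$, we obtain
\[
\nu(B)\leq\int_B|k||1+\phi|+\int_B|\phi|\,d\nu\leq C\sqrt\e\,(1+m).
\]
Larger balls are handled by covering. Thus $m\leq C\sqrt\e(1+m)$, and so $m\leq Cr^{-\sigma/2}$.

By \eqref{eqn:MZ} and the extension theorem for an annulus,
\[
\int_{A(r,2r)}|k||\phi|\leq Cr^{-\sigma/2}\int_{A(r,2r)}\big(|\partial\phi|+|\phi|/r\big).
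\]
Sum over $r=2^js$, and note that $\sigma/2>1/4$. Integration along rays gives $\int_{|x|>s}|x|^{-5/4}|\phi|\leq\int_{|x|>s}|x|^{-1/4}|\partial\phi|$, and the lemma follows.
\end{proof}

The second estimate says that at scales near $R$, the tensor $k$ has the critical size $R^{-n/2}$ on average.

\begin{lma}\label{lma:average}
If $Z\subset A(r_0,2R)$ has measure at most $s^n$, then
\[
\int_Z|k|\leq C\big(R^{1/2}s^{(n-1)/2}+R^{3/4}\big).
\]
\end{lma}

\begin{proof}
Let $r_0\leq r\leq R$ and $L_r=1+\log(R/r)$. Keep $g$ on $A(r,5R)$, and join it to $\delta$ across $A(r/64,r)$ and across $A(5R,320R)$. On the resulting copy of $\R^n$, apply Lemma~\ref{lma:form} with $V_1=|k|^21_{A(r,5R)}$. Here $V_2$ consists of the two functions in \eqref{eqn:V} and of $-(\tr_gk)^21_{A(r,5R)}$.

We have $|V_2|\leq C|x|^{-2-\sigma}1_{\{|x|\geq r/64\}}$, so both of its norms are small. By \eqref{eqn:radii}, $\int V_2\geq-CL_r$. So there is $\phi\in C_c^\infty(\R^n)$ with
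\[
\int|\partial\phi|^2+\int_{A(r,2r)}|k|^2(1+\phi)^2\leq CL_r .
\]
Lemma~\ref{lma:morrey} and Hardy's inequality give $\int_{A(r,2r)}|k|\phi^2\leq Cr^{3/4}L_r$. Since $1\leq2|1+\phi|+4\phi^2$ and $L_r\leq R/r$, it follows that
\[
\int_{Z\cap A(r,2r)}|k|\leq C(R/r)^{1/2}\min(r,s)^{n/2}+Cr^{3/4}L_r .
\]
Now sum over dyadic $r$.
\end{proof}

\section{Jang graph from the given data}\label{sec:Jang}

For a function $f$ on an initial data set, put
\[
\bar g=g+df^2,\quad W=\sqrt{1+|\nabla f|_g^2},\quad w=\frac{\nabla f}W,\quad\II=\frac{\nabla^2f}W,\quad\Theta=\tr_{\bar g}(\II-k).
\]
Let $X$ be the $\bar g$-dual of $(\II-k)(w,\cdot)$. The Schoen--Yau identity \cite{SY}, in the form valid for arbitrary $f$ \cite{BK}, reads
\begin{equation}\label{eqn:SY}
\scal(\bar g)=2(\mu-J(w))+|\II-k|_{\bar g}^2+\Q_{\bar g}(X)+\Theta^2+2\Theta\tr_gk+2w(\Theta).
\end{equation}

We first remove the other ends. Choose a connected smooth domain that contains the $R$-neighbourhood of $\{|x|\geq r_0\}$ and is compact modulo this set. If it has boundary, glue in a mirror copy whose end is closed up by a point, and extend $g$ and $k$ arbitrarily. Call the result $M_R$.

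Let $k_R=\chi_Rk$, with $\chi_R=1$ off the end, and let $\mu_R,J_R$ belong to $(g,k_R)$. We have $|\nabla\chi_R|^2\leq C(1-\chi_R^2)R^{-2}$. So on the end, for $|w|\leq1$,
\begin{equation}\label{eqn:cut-k}
\begin{split}
2(\mu_R-J_R(w))&\geq(1-\chi_R^2)\big(|k|^2-(\tr_gk)^2\big)-C|k||\nabla\chi_R||w|\\
&\geq-(\tr_gk)^21_{\{|x|\geq R\}}-CR^{-2}|w|^2 .
\end{split}
\end{equation}

Let $d>0$ be a smooth function that equals $R$ off $\{|x|>2R\}$, is nonincreasing in $|x|$ with $|\partial d|\leq2$, and equals a small constant $d_0$ for $|x|\geq3R$. Put $\tau=\Lambda d^{-2}$, where $\Lambda$ is a large dimensional constant. We consider the equation
\begin{equation}\label{eqn:Jang}
\tr_{\bar g}(\II-k_R)=\tau f,\qquad\text{that is,}\qquad\dv_gw=\tr_{\bar g}k_R+\tau f .
\end{equation}

\begin{lma}\label{lma:existence}
Equation \eqref{eqn:Jang} has a smooth solution on $M_R\setminus\{|x|>5R\}$ such that $\max_{A(3R,5R)}|f|=\max_{|x|=3R}|f|$. For fixed $R$, it tends to zero in $C^3(A(4R,5R))$ as $d_0\to0$. Wherever $(M_R,g,k)$ agrees with the given data,
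\begin{equation}\label{eqn:scal-Jang}
\scal(\bar g)\geq\Q_{\bar g}(X)-\mathcal N,
\end{equation}
where $\mathcal N=2(\tr_gk)^2$ on $\{|x|\geq R\}$ and $\mathcal N=\min\big((\tr_gk)^2,2\tau|f||\tr_gk|\big)$ elsewhere.
\end{lma}

\begin{proof}
Add a point at infinity to $M_R$, and change $g$ on $\{|x|>6R\}$ so that it extends smoothly. On this closed manifold we use the continuity method of \cite[Section 4]{SY}, which works in every dimension. The maximum principle gives $|f|\leq CR^2\max|k_R|$. At a maximum of $|\nabla f|$ it gives $\tau|\nabla f|\leq C'(1+|f||\nabla\tau|)$, where $C'$ may depend on $R$. The linearization is invertible since $\tau>0$.

For $|x|\geq3R$ the equation is $\dv_gw=\tau f$ with constant $\tau$, which gives the assertion about maxima. On $A(3R,6R)$ the functions $\pm C'(e^{-\lambda(|x|-3R)}+e^{-\lambda(6R-|x|)})$, with $\lambda=\sqrt\tau/C'$, are barriers. So $f$ is exponentially small in $\sqrt\tau$ near $A(4R,5R)$. The interior gradient estimate and Schauder estimates give the convergence in $C^3$.

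Now insert $\Theta=\tau f$ into \eqref{eqn:SY}. For large $\Lambda$ we have $|\nabla\tau|\leq\tau^{3/2}$, so
\[
2w(\Theta)\geq2\tau|w|^2-2|f||\nabla\tau||w|\geq\tau|w|^2-\Theta^21_{\{|x|\geq2R\}} .
\]
The term $\tau|w|^2$ absorbs the last term of \eqref{eqn:cut-k}. On $\{|x|\geq2R\}$ we have $k_R=0$. Elsewhere we use $\Theta^2+2\Theta\tr_gk_R\geq-\min\big((\tr_gk)^2,2|\Theta||\tr_gk|\big)$.
\end{proof}

We choose $d_0$ so small that $|f|\leq R^{-n}$ on $A(4R,5R)$, and so that cutting $f$ off to zero there changes \eqref{eqn:Jang} and \eqref{eqn:scal-Jang} by at most $R^{-n-1}$.

On the end, let $F=\sqrt{\det g}\,w$ and $\Psi(p)=\min(|p|,|p|^2)$. Then
\begin{equation}\label{eqn:structure}
|F|\leq2\min(1,|\partial f|),\qquad F\cdot\partial f\geq c\,\Psi(\partial f),
\end{equation}
with dimensional $c$. We need a version of De Giorgi's lemma under these conditions.

\begin{lma}\label{lma:DG}
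There is $b_0(n)>0$ with the following property. Let $v$ and $F$ be smooth on $\overline{B_{2\ell}}$ and satisfy \eqref{eqn:structure} with $v$ in place of $f$. Let $a>0$ and $0\leq b\leq\min(a,b_0)$. Suppose that $\int F\cdot\partial\phi\leq b\int|\partial\phi|$ for all Lipschitz $\phi\geq0$ with compact support in $B_{2\ell}\cap\{v\geq0\}$.
\begin{enumerate}
\item[(i)] If $v\leq a\ell$, then $\int_{B_\ell}\Psi(\partial v_+)\leq Ca^2\ell^n$.
\item[(ii)] Suppose that $v\leq a\ell$ or that $a\geq1$. For $0<\lambda\leq1$ there is $c(n,\lambda)>0$ such that $|\{v>0\}|\leq c(n,\lambda)\ell^n$ implies $v\leq\lambda a\ell$ on $B_\ell$.
\end{enumerate}
\end{lma}

\begin{proof}
Take $\ell=1$. For $t\geq0$ and a cutoff $\zeta$, test with $\zeta^2u$, where $u=\min((v-t)_+,a)$. Put $m=\|\zeta\|_{C^1}^2|\{v>t\}\cap\operatorname{supp}\zeta|$. If $v\leq a$, then $|F|^2\leq4\Psi(\partial u)$ almost everywhere on $\{u>0\}$, and we get $\int\zeta^2\Psi(\partial u)\leq Ca^2m$. This proves (i). If $a\geq1$, then $|F|\leq2$ gives $\int\zeta^2\Psi(\partial u)\leq Cam$.

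In either case $\int|\partial(\zeta^2u)|\leq Cam$. Let $m_j$ be the measure of $\{v>\lambda a(1-2^{-j})\}\cap B_{1+2^{-j}}$. The $L^1$ Sobolev inequality gives $m_{j+1}^{1-1/n}\leq C\lambda^{-1}8^jm_j$. So $m_j\to0$ if $m_0$ is small.
\end{proof}

\begin{prop}\label{prop:height}
There are $r_2>r_1>r_0$ such that, for large $R$:
\begin{enumerate}
\item[(i)] $|f|\leq CR^{3/4}$ and $\tau|f|\leq CR^{-5/4}$ on $A(r_1,5R)$;
\item[(ii)] $\osc_{A(r_1,r)}f\leq Cr^{7/8}$ and $\int_{A(r,2r)}(W-1)\,dx\leq Cr^{n-1/4}$ for $r_2\leq r\leq2R$;
\item[(iii)] $\int_{A(r_2,5R)}\mathcal N\,W\,dx\to0$ as $R\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
We estimate $f$ from above. The estimates from below are symmetric.

\emph{Step 1: level sets.} Let $r\leq5R$ and let $t>\max_{|x|=r}f$ be a regular value. Put $Z_t=\{f>t\}\cap A(r_0,r)$ and $s=s(t)=|Z_t|^{1/n}$. Let $P$ be the area of $\{f=t\}\cap A(r_0,r)$. The isoperimetric inequality outside a ball gives $P\geq cs^{n-1}$. Integrating \eqref{eqn:Jang} over $Z_t$, and using $|w|\leq1$ on $|x|=r_0$, we get
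\begin{equation}\label{eqn:flux}
\int_{\{f=t\}\cap A(r_0,r)}|w|+\int_{Z_t}\tau f\leq C+C\int_{Z_t}|k_R| .
\end{equation}
Suppose that the mean of $|w|$ on the level set is at most $m(s)\leq\frac14$. Then $|\partial f|\leq Cm(s)$ on half of it, and the coarea formula gives $-s'(t)\geq c/m(s)$. Hence:
\begin{equation}\label{eqn:ODE}
\text{$s$ falls from $s_2$ to $s_1$ while $t$ rises by at most }C\int_{s_1}^{s_2}m(s)\,ds .
\end{equation}

Take $r=5R$ and $t>R^{-n}$. Lemma~\ref{lma:average} and \eqref{eqn:flux} give $R^{-2}ts^n\leq CR^{n/2}$. So $s\leq R$ once $t\geq CR^{2-n/2}$. By Lemma~\ref{lma:morrey}, $\int_{Z_t}|k|\leq Cs^{n-5/4}+Cs^{-1/4}P$. So we may take $m(s)=Cs^{-1/4}$ for $s\geq s_0$, where $s_0$ is a constant. Thus $s(t)\leq s_0$ for some $t\leq CR^{3/4}$. Now apply Lemma~\ref{lma:DG}(ii) to $v=f-t$, with $a=1$ and a constant $\ell\gg s_0$. The hypothesis on $F$ holds by Lemma~\ref{lma:morrey}, since the capillary term has the favourable sign. This gives $|f|\leq CR^{3/4}$ on $A(r_1,5R)$ for a fixed $r_1$.

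Next take $2r_1\leq r\leq R$. Then $\tau f\geq-CR^{-5/4}$ on $Z_t$, and $R^{-5/4}s^n\leq Cs^{-1/4}P$. So the same argument, starting from $s\leq Cr$, gives after enlarging $r_1$
\begin{equation}\label{eqn:maxprin}
\osc_{A(r_1,r/2)}f\leq\osc_{|x|=r}f+Cr^{3/4}.
\end{equation}

Finally, return to $r=5R$. By Lemma~\ref{lma:average} we may also take $m(s)=CR^{1/2}s^{(1-n)/2}$ for $s\geq s_R:=CR^{1/(n-1)}$. Then \eqref{eqn:ODE} gives
\begin{equation}\label{eqn:distribution}
\big|\{|f|>CRs^{1-n/2}\}\cap A(r_0,5R)\big|\leq s^n\qquad\text{for }s_R\leq s\leq R .
\end{equation}

\emph{Step 2: the bound on $\tau f$.} Let $y$ maximize $|f|/d^2$ on $A(r_1,5R)$. By Lemma~\ref{lma:existence} we may take $|y|\leq3R$. If $d(y)\geq R/2$, then (i) follows from Step 1. Otherwise let $\ell=d(y)/100$, and suppose that $f(y)>0$. On $B_{4\ell}(y)$ we have $k_R=0$ and $|f|\leq2f(y)$.

Testing \eqref{eqn:Jang} with $\zeta^2f$ gives $\int\tau\zeta^2f^2\leq C\int|\partial\zeta|^2f^2$. So the mean of $f^2$ on $B_{2\ell}(y)$ is at most $C(n)\Lambda^{-1}f(y)^2$. For large $\Lambda$ we may apply Lemma~\ref{lma:DG}(ii) to $v=f-f(y)/2$, with $b=0$, $a=2f(y)/\ell$ and $\lambda=1/8$. It gives $f(y)\leq\frac34f(y)$, which is absurd. This proves (i).

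By (i) and Lemma~\ref{lma:morrey}, on balls of radius comparable to $r$ at distance comparable to $r$ from the origin,
\begin{equation}\label{eqn:b}
\Big|\int F\cdot\partial\phi\Big|\leq Cr^{-1/4}\int|\partial\phi|
\end{equation}
for all Lipschitz $\phi$ with compact support.

\emph{Step 3: oscillation.} Let $r_*$ be the largest $r$ with $\osc_{A(r_1,r)}f\geq r^{7/8}$, if there is one. By (i), $r_*/R\to0$. Suppose that $r_*\to\infty$ along a subsequence. Fix $x_0$ with $|x_0|=2r_1$ and set
\[
a=r_*^{-1/8},\qquad v(y)=r_*^{-7/8}\big(f(r_*y)-f(x_0)\big).
\]
Then $|v(y)|\leq\max(1,|y|)^{7/8}$.

Let $y$ range over a compact subset of $\R^n\setminus\{0\}$. By \eqref{eqn:b} and Lemma~\ref{lma:DG}(i), the mean of $\Psi(\partial f)$ there is $O(a^2)$. Hence $v$ is bounded in $W^{1,1}_{\mathrm{loc}}$. Moreover $|F-\partial f|\leq C\Psi(\partial f)+C|g-\delta||\partial f|$ and $r_*^{-1/4}=a^2$. So \eqref{eqn:b} shows that $\Delta v\to0$ in the sense of distributions.

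A subsequence therefore converges in $L^1_{\mathrm{loc}}$ to a harmonic function on $\R^n\setminus\{0\}$. This function is bounded near $0$ and grows sublinearly, so it is constant. By Lemma~\ref{lma:DG}(ii) the convergence is locally uniform. Then \eqref{eqn:maxprin} with $r=2r_*$ gives $\osc_{A(r_1,r_*)}f=o(r_*^{7/8})$, a contradiction.

So $r_*$ is bounded, and $\osc_{A(r_1,r)}f\leq Cr^{7/8}$ for all $r\leq5R$. The area bound in (ii) follows from \eqref{eqn:b} and Lemma~\ref{lma:DG}(i), since $W-1\leq C\Psi(\partial f)$.

\emph{Step 4: the error term.} We have $\mathcal N\leq C|x|^{-n}$, and $\mathcal N\to0$ locally uniformly by (i). By (ii) and dominated convergence over dyadic annuli, $\int\mathcal N(W-1)\,dx\to0$. Also $\int_{A(R,5R)}\mathcal N\,dx\to0$.

The decreasing rearrangement of $|\tr_gk|$ at volume $s^n$ is at most $\omega(s)s^{-n/2}$, where $\omega$ is bounded and tends to $0$ at infinity. By the Hardy--Littlewood rearrangement inequality, (i) and \eqref{eqn:distribution},
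\[
\int_{A(r_2,R)}\tau|f||\tr_gk|\leq CR^{-5/4}s_R^{n/2}+\frac CR\int_0^{CR}\omega(s)\,ds .
\]
Since $s_R^{n/2}\leq CR^{3/4}$, the right side tends to $0$.
\end{proof}

Cut $f$ off to zero in $A(4R,5R)$. Then join $g$ to $\delta$ across $A(5R,320R)$ by Proposition~\ref{prop:smoothing}. This turns $\bar g$ into a metric $\hat g_R$ on $M_R$ that is Euclidean outside a compact set.

\begin{lma}\label{lma:sobolev}
If $r_2$ is large enough, then for all $\phi\in C_c^\infty(\{|x|>r_2\})$,
\[
\|\phi\|_{L^{2n/(n-2)}(\hat g_R)}\leq C\|\nabla\phi\|_{L^2(\hat g_R)} .
\]
Moreover $\int_{|x|=r_2}|\phi|\leq C\|\nabla\phi\|_{L^2(\hat g_R)}$ for all $\phi\in C_c^\infty(M_R)$.
\end{lma}

\begin{proof}
On the end, $\hat g_R$ is uniformly equivalent to the metric of the Euclidean graph of $f$ in $\R^{n+1}$. We argue as for minimal graphs. Consider the bounded, vertically invariant vector field
\[
\mathcal Z=(1-\chi_{r_1})\big(-F,\ (1+|\partial f|^2)^{-1/2}\big)
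\]
on $\R^{n+1}$. Over $\{|x|\geq2r_1\}$, its component along the upward normal of the graph is at least $c$. By \eqref{eqn:Jang} and Proposition~\ref{prop:height}(i), $|\dv\mathcal Z|\leq C|k|1_{\{|x|\geq r_1\}}+C(1+|x|)^{-5/4}$. Applying Lemma~\ref{lma:morrey} and integration along rays on each horizontal slice, we obtain
\[
\int|u||\dv\mathcal Z|\leq C\int(1+|x|)^{-1/4}|\partial u|
\]
for all compactly supported $u\in BV(\R^{n+1})$.

Let $D$ be a compact smooth domain in the graph over $\{|x|>r_2\}$. By the isoperimetric theorem of Federer--Fleming \cite{FF}, there is a compactly supported integral current $T$ with $\partial T=\partial D$ and mass $|T|\leq C|\partial D|^{n/(n-1)}$. The cycle $D-T$ is the boundary of a compactly supported $BV$ function $u$. The divergence theorem gives
\[
c|D|\leq C|T|+Cr_2^{-1/4}|D| .
\]
For large $r_2$ we conclude that $|D|\leq C|\partial D|^{n/(n-1)}$. This implies the Sobolev inequality.

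For the second assertion, integrate along rays:
\[
\int_{|x|=r_2}|\phi|\leq C\int_{|x|>r_2}|x|^{1-n}|\partial\phi|\leq C\Big(\int_{|x|>r_2}|x|^{2-2n}W\Big)^{\frac12}\Big(\int_{|x|>r_2}\frac{|\partial\phi|^2}W\Big)^{\frac12}.
\]
The first factor is bounded by Proposition~\ref{prop:height}(ii). The second is at most $C\|\nabla\phi\|_{L^2(\hat g_R)}$.
\end{proof}

\section{Rigidity of initial data with $C^0$ decay}\label{sec:rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Write $f_R$ for the solution of Section~\ref{sec:Jang}, and let $c_R=f_R(x_0)$, where $|x_0|=2r_1$. By Proposition~\ref{prop:height}(i), $R^{-2}c_R\to0$.

Let $\mathcal S_R$ be the subgraph of $f_R-c_R$. Calibration by the vertical translates of its normal shows that $\mathcal S_R$ locally minimizes
\[
\mathrm{Per}(\mathcal S)+\int_{\mathcal S}\big(\tr_{\bar g}k_R+\tau(t+c_R)\big),
\]
where $t$ is the height and $\tr_{\bar g}k_R$ is regarded as a given function on the base. The integrand is bounded on compact subsets of $M\times\R$, uniformly in $R$. By the compactness theorem for almost minimizers \cite{Maggi}, a subsequence converges to an almost minimizer $\mathcal S\subset M\times\R$, and the boundaries converge locally in the Hausdorff sense.

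Consider the open set of points of $M$ near which $f_R-c_R$ is uniformly bounded along this subsequence. By Proposition~\ref{prop:height}(ii) it contains $\{|x|>r_1\}$. Let $U$ be its component that contains this set. By the interior gradient estimate \cite{Eichmair2009} and Schauder theory, $f_R-c_R$ converges smoothly on $U$ to a solution $f$ of $\tr_{\bar g}(\II-k)=0$. From here on $\bar g$, $w$, $\II$ and $X$ belong to $f$. By \eqref{eqn:SY},
\[
\scal(\bar g)=\Q_{\bar g}(X)+G,\qquad G:=2(\mu-J(w))+|\II-k|_{\bar g}^2\geq0 .
\]

\begin{claim}\label{claim:variation}
Let $D\subset U$ be a compact connected smooth domain containing $A(r_2,2r_2)$. Let $q$ be a smooth symmetric $2$-tensor and $V_0$ a smooth function, both supported in the interior of $D$ and sufficiently small in $C^0$. Suppose that $\scal(\bar g+q)\geq\Q_{\bar g+q}(X)+V_0$ on $D$. Then
\[
\int V_0\,d\mathrm{vol}_{\bar g+q}-c_nE_*\leq C_D\sup V_0^2 .
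\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:variation}]
We apply Lemma~\ref{lma:form} to $(M_R,\hat g_R+q)$. Since $\hat g_R\to\bar g$ smoothly on $D$, Lemma~\ref{lma:sobolev} and the Poincar\'e inequality on $D$ give the required Sobolev inequality on $D\cup\{|x|\geq r_2\}$. Its constant $C_S$ is independent of $R$.

Fix a large number $L$. Let $\rho\geq0$ be a smooth function that vanishes on $\{|x|\geq r_2\}$, differs by at most $1$ from the $(\hat g_R+q)$-distance to this set, and has $|\nabla\rho|\leq2$. Choose a smooth nondecreasing function $\varphi$ with $\varphi(0)=16/L$ and $\varphi'\leq\varphi^2/8$ that is constant on $[L,\infty)$. This constant can be arbitrarily large, because the corresponding differential equation blows up at $L/2$. Put $\Phi=\chi_{r_2}\varphi(\rho)$. Then $\Phi^2-2|\nabla\Phi|$ is at least $-C/L$ on $A(r_2,2r_2)$, and at least $\Phi^2/2\geq L^{-2}$ off $\{|x|\geq r_2\}$.

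Consider points off $\{|x|\geq r_2\}$. Those with $\rho\leq L$ lie in a fixed compact subset of $M$, and $|f_R-c_R|\leq CL$ there. So $\mathcal N\to0$ uniformly on them, and $\Phi^2/2$ absorbs $\mathcal N$ for large $R$. On the compact set $\{\rho\geq L\}$, we choose the constant value of $\Phi$ so large that $\Phi^2$ exceeds all other terms.

Now use \eqref{eqn:scal-Jang}, Proposition~\ref{prop:smoothing}, and the smooth convergence on $D$. The differential inequality in Lemma~\ref{lma:form} holds with $V_1=0$ and
\[
V_2=V_0+V-(\mathcal N+R^{-n-1})1_{A(r_2,5R)}-\big(C/L+o(1)\big)1_D ,
\]
where $V$ is the function in \eqref{eqn:V} for $r=40R$.

The third term is bounded, and it tends to zero in $L^1$ by Proposition~\ref{prop:height}(iii). So it also tends to zero in $L^{n/2}$ and $L^{2n/(n+2)}$. Since $\sigma>(n-2)/2$, the function $V$ tends to zero in these two norms as well. Finally, $\int V\geq-c_nE(40R)-o(1)$. The left side of the conclusion of Lemma~\ref{lma:form} is nonnegative, so
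\[
\int V_0-c_nE(40R)\leq C_D\big(\sup V_0^2+L^{-1}\big)+o(1).
\]
Let $R\to\infty$ and then $L\to\infty$.
\end{proof}

Taking $q=0$ and $V_0=0$ gives $E_*\geq0$. So $E_*=0$, and the inequality in Theorem~\ref{thm:energy} is proved.

Next let $\zeta\in C_c^\infty(U)$ with $0\leq\zeta\leq1$, and let $t>0$ be small. The choice $q=0$, $V_0=t\zeta G$ gives $t\int\zeta G\leq Ct^2$. Hence $G=0$, so that $\II=k$, $X=0$ and $\scal(\bar g)=0$ on $U$. Now take $q=-t\zeta\Ric(\bar g)$ and $V_0=\scal(\bar g+q)$. Then $V_0=O(t)$ and $\int V_0=t\int\zeta|\Ric(\bar g)|^2+O(t^2)$. Hence $\Ric(\bar g)=0$ on $U$.

\begin{claim}\label{claim:entire}
We have $U=M$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:entire}]
Otherwise there is a small open geodesic ball $B\subset U$ whose boundary contains a point $p\notin U$. On $B$ we have $\nabla^2f=\sqrt{1+|\nabla f|^2}\,k$. Gronwall's inequality along radial geodesics bounds $\nabla f$, and then $\nabla^2f$. So $f$ extends in $C^1$ to $\overline B$.

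A blow-up of $\mathcal S$ at $(p,f(p))$ is a perimeter minimizing set in $\R^{n+1}$. Over a half-space of $\R^n$ it is the subgraph of a linear function. The regular part of an entire minimizing boundary is real analytic and connected \cite{BoG}. Hence the blow-up is the subgraph of that linear function everywhere.

By Hausdorff convergence of the boundaries, there is a small vertical cylinder around $(p,f(p))$ whose top lies outside $\overline{\mathcal S}$ and whose bottom lies in the interior of $\mathcal S$. The same is then true for $\mathcal S_R$ when $R$ is large. So $f_R-c_R$ is uniformly bounded near $p$, and $p\in U$. This is a contradiction.
\end{proof}

Thus $\bar g=g+df^2$ is a complete Ricci-flat metric on $M$. By Proposition~\ref{prop:height}(ii), $\int_{A(r,2r)}(W-1)\leq Cr^{n-1/4}$ for all large $r$. So, outside a set of directions whose measure tends to zero, the radial segment from $|x|=r_2$ to $|x|=r$ has $\bar g$-length at most $(1+o(1))r$. Since $d\mathrm{vol}_{\bar g}\geq d\mathrm{vol}_g$, the asymptotic volume ratio of $\bar g$ is at least $1$. By the Bishop--Gromov theorem, $(M,\bar g)$ is isometric to $\R^n$.

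The graph of $f$ in $(\R\times M,-dt^2+\bar g)=\R^{1,n}$ has induced metric $\bar g-df^2=g$. Its second fundamental form is
\[
\frac{\bar\nabla^2f}{\sqrt{1-|df|_{\bar g}^2}}=W\cdot\frac{\nabla^2f}{W^2}=\II=k .
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eqn:energy}, $|E(r)|\leq Cr^{n-2}\sup_{A(r,2r)}|g-\delta|\to0$. Apply Theorem~\ref{thm:energy}.
\end{proof}

\appendix

\section{Initial data on $\R^n$ with critical decay rates}\label{sec:append}

The following examples are of a standard type. Both have $\mu>0$ and $J=0$, so they satisfy the dominant energy condition and do not lie in Minkowski space. Let $c>0$ be arbitrary.

First take $k=0$ and
\[
g=\big(1+c(1+|x|^2)^{\frac{2-n}2}\big)^{\frac4{n-2}}\delta .
\]
The function in parentheses is strictly superharmonic, so $\scal(g)>0$. Here $\tr_gk=0$ and $|g-\delta|\leq Cc|x|^{2-n}$ for large $|x|$.

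Next take $g=\delta$ and $k=c\,\partial^2\varphi$, where $\varphi$ is the smooth radial function with $\varphi'(r)=r(1+r^2)^{-n/4}$. Then $J=0$ and
\[
2\mu=c^2(n-1)r^{1-n}\big(r^{n-2}(\varphi')^2\big)'=c^2n(n-1)(1+r^2)^{-\frac n2-1}>0 .
\]
Here $|k|\leq Cc|x|^{-n/2}$ and $E(r)\equiv0$. So the condition on $\tr_gk$ is sharp both in Theorem~\ref{thm:main} and in the equality case of Theorem~\ref{thm:energy}.

\end{document}
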